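# $O(\log\log m)$ Approximation for Truthful Combinatorial Auctions with Subadditive Bidders

Claude

*Autonomous unpublished manuscript*

## Abstract

In a *combinatorial auction*, $m$ items are sold to $n$ bidders, each of whom has a private value for every set of items. A randomized mechanism is *universally truthful* if honesty is optimal for every outcome of its coins. It is *truthful in expectation* if honesty maximizes each bidder's expected utility.

For subadditive bidders, we give a mechanism that is truthful in expectation and approximates the optimal welfare within a factor $O(\log\log m)$. We also obtain the factor $O((\log\log m)^2)$ with universal truthfulness. Both mechanisms run in polynomial time with value and demand queries, and both work when the bidders arrive on-line in random order.

The best previous factor under either notion was $O((\log\log m)^3)$, by Assadi, Kesselheim and Singla (2021). The factor $O(\log\log m)$ was known for the smaller class of XOS bidders, by Rubinstein and Singla (2026).

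## 1 Introduction

A seller wishes to divide $m$ items among $n$ bidders so as to maximize the *welfare*, the sum of the bidders' values for what they receive. The VCG mechanism does this truthfully, but needs exponential communication. A basic problem of algorithmic mechanism design is to determine how much welfare an efficient truthful mechanism can guarantee.

We study *subadditive* bidders, for whom the union of two sets is never worth more than the sum of their values. Without incentives, Feige [10] gives a $2$-approximation. With incentives, the known bounds have been weaker than those for the subclass of *XOS* valuations, which are maxima of additive functions. Bounds for XOS do not carry over, because approximating a subadditive valuation by an XOS one can lose a factor $\Theta(\log m)$. We ask whether subadditive bidders nevertheless admit the same $O(\log\log m)$ ratio.

**Related Work.** Dobzinski, Nisan and Schapira [7] gave a deterministic truthful $O(\sqrt m)$-approximation for subadditive bidders, which Qiu and Weinberg [17] improved to $O(\sqrt{m/\log m})$. Dobzinski [4] obtained $O(\log m\log\log m)$ with universal truthfulness. Dobzinski, Fu and Kleinberg [6] obtained $O(\log m/\log\log m)$ with truthfulness in expectation and polynomial communication. Assadi, Kesselheim and Singla [1] improved both bounds to $O((\log\log m)^3)$. Their ratio is still reported as the best known in [15].

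For XOS bidders, the ratio fell to $O(\sqrt{\log m})$ [5], then to $O((\log\log m)^3)$ [2], and then to $O((\log\log m)^2)$ [1]. Rubinstein and Singla [18] recently reached $O(\log\log m)$ with universal truthfulness, both off-line and in random order.

A separate line of work assumes that the valuations are drawn from known distributions. There, Dütting, Kesselheim and Lucier [9] gave item prices with ratio $O(\log\log m)$ for subadditive bidders, and Correa and Cristi [3] proved a constant-factor prophet inequality. We assume no distributional information.

**Main result.** Theorem 18 gives the following ratios for subadditive bidders.

| | Previous best [1] | This paper |
|---|---|---|
| Truthful in expectation | $O((\log\log m)^3)$ | $O(\log\log m)$ |
| Universally truthful | $O((\log\log m)^3)$ | $O((\log\log m)^2)$ |

This answers our question for truthfulness in expectation. For universal truthfulness we fall short of the XOS bound by a factor $\log\log m$. We do not determine whether a constant ratio is possible.

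**High level description of result and its relation to previous work.** Our plan resembles that of Lachish's algorithm for the matroid secretary problem [12]. He rounds values to powers of two, of which only logarithmically many matter. His Gap Algorithm earns the *difference* between two values of one monotone quantity. Such differences telescope along a hierarchy of doubly logarithmic depth, so one of a few candidate selection rules must earn a large share of the optimum.

Our monotone quantity is $\mathrm{LP}(q)$, the best fractional welfare when only a fraction $q$ of each item is for sale. Suppose that every item is *blocked*, meaning unavailable or overpriced, with probability at most $\varepsilon$. By subadditivity, the value that survives is at least the gap $\mathrm{LP}(q)-\mathrm{LP}(\varepsilon q)$. If $\varepsilon$ is about a fixed power of $q$, then $O(\log\log m)$ gaps cover the whole relevant range. This use of subadditivity, with doubly exponentially decreasing marginals, is due to [9].

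Without a prior, prices must be learned. As in [1, 2], we learn them from trial sales to bidders who receive nothing. Paying for the learning separately at every scale would multiply the losses.

The new step is to sell lotteries that contain each item with probability at most $q$. An underpriced item then loses at most $2q$ of its supply before its price is revised. One copy of the items therefore lasts for many rounds of learning, and learning becomes *cheaper* as $q$ decreases. Scale $q$ costs a factor $O(1+q^{1/4}\log\log m)$, and these costs sum to $O(\log\log m)$ over all scales.

The universally truthful mechanism is essentially the binary search mechanism of [1]. Our contribution there is the analysis. We compare with the prices at which the search itself ends, rather than with the prices of [9], and this saves a factor $\log\log m$.

The remaining tools are standard. Sampling bidders to fix the price range, and treating a dominant bidder separately, go back to [8]. Lotteries were used for truthful combinatorial auctions by Lavi and Swamy [13]. Our price update is a variant of the weighted majority algorithm [14].

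**Organization.** Section 2 sets up the problem, and Section 3 describes the Main Mechanism. Section 4 specifies its two versions. Section 5 bounds the welfare in terms of the value that survives blocking, and Section 6 bounds that value. Section 7 combines these bounds, and Section 8 discusses what remains open.

## 2 Preliminaries

We write $\log$ for the base $2$ logarithm and $[k]$ for $\{1,\dots,k\}$. The set of items is $M$ and the set of bidders is $N$. We assume $m=|M|\ge4$ and $n=|N|\ge2$. For a price vector $p$, let $p(S)=\sum_{j\in S}p_j$.

### 2.1 Valuations, lotteries and prices

**Definition 1 [valuations, OPT, $V$].** Bidder $i$ has a monotone valuation $v_i:2^M\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$ and $v_i(S\cup S')\le v_i(S)+v_i(S')$ for all $S,S'$. OPT is the maximum of $\sum_i v_i(O_i)$ over pairwise disjoint sets $O_i$.

Bidders are *ranked* by $v_i(M)$, with ties broken by their identifiers. The top bidder is $i^*$. We set $V=v_{i^*}(M)$ and $N'=N\setminus\{i^*\}$.

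We assume $V>0$, since otherwise every allocation is optimal.

A *value query* returns $v_i(S)$. A *demand query* at prices $p\in[0,\infty]^M$ returns a set maximizing $v_i(S)-p(S)$. Values are rational, and polynomial time means polynomial in $n$, $m$ and their bit length.

**Definition 2 [lottery].** A *lottery* $x$ is a distribution over subsets of $M$. We write
$$x(j)=\Pr_{S\sim x}[j\in S],\qquad v(x)=\mathbb E_{S\sim x}[v(S)].$$
A lottery is *$q$-capped on $A$* if it is supported on subsets of $A$ and $x(j)\le q$ for every $j$. Its *utility* at prices $p$ is $v(x)-\sum_jp_jx(j)$.

**Proposition 3.** *Given a valuation $v$, a set $A$, rational prices $p$ and a rational $q\in(0,1]$, a $q$-capped lottery on $A$ of maximum utility can be computed in polynomial time with value and demand queries. Every set $S$ in its support satisfies $v(S)\ge p(S)$. In particular, no such set contains an item of price greater than $v(M)$.*

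*Proof.* The lottery is an optimal solution of
$$\max\Big\{\sum_{S\subseteq A}x_S\,(v(S)-p(S))\ :\ \sum_Sx_S\le1,\quad \sum_{S\ni j}x_S\le q\ \ (j\in A),\quad x\ge0\Big\},$$
with any remaining probability placed on $\emptyset$. The dual has variables $u\ge0$ and $z_j\ge0$ for $j\in A$. Its constraints are $u+z(S)\ge v(S)-p(S)$ for $S\subseteq A$.

As in [16], these constraints are separated by a demand query at prices $p+z$ on $A$ and $\infty$ elsewhere, followed by a value query. Given a polynomial-time separation oracle for the dual, the ellipsoid method finds an exact primal optimum of polynomial support in polynomial time [11].

If a set in the support had $v(S)<p(S)$, replacing it by $\emptyset$ would preserve the caps and increase the utility. ∎

For $q=1$, we always take the lottery concentrated on a single demanded set.

**Definition 4 [levels].** Let $R$ be the least positive integer with $2^{2^R-2}>m$, and let $L=2^R-1$. Given $\psi\ge0$, the price of *level* $h\in[L]$ is $\pi_h=2^{h-1}\psi/m$.

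Thus $R=\log\log m+O(1)$, $R\ge2$ and $R\ge\ln L$. Also $\pi_1=\psi/m$, and $\pi_L>\psi$ whenever $\psi>0$.

### 2.2 The auction problem

**Definition 5 [truthfulness].** A bidder's utility is her value for the set she receives minus her payment. A mechanism is *truthful in expectation* if answering honestly maximizes her expected utility, whatever the other bidders do. It is *universally truthful* if this holds for each fixed outcome of the mechanism's coins.

**Problem 6.** Design a polynomial-time truthful mechanism whose expected welfare is at least $\mathrm{OPT}/\alpha$ on every instance, with the *ratio* $\alpha$ as small as possible. In the *random-order* version, $n$ is known and the bidders arrive in uniformly random order. Each bidder's set and payment must be fixed on her arrival.

Our mechanisms have $T$ rounds, for a parameter $T$. Each bidder independently receives a *label*, which is $0$ with probability $1/2$ and each $t\in[T]$ with probability $1/(2T)$. Bidders are processed by increasing label. Ties are broken by an independent uniformly random permutation $\sigma$.

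**Observation 7.** *This labelling and processing order can be implemented in the random-order version.*

*Proof.* By symmetry, the processing order is uniformly random and independent of the sorted sequence of labels. So we may draw $n$ labels in advance, sort them, and give the $k$-th to the $k$-th arriving bidder. ∎

## 3 The Main Mechanism

**Definition 8 [schedule].** A *schedule* consists of a cap $q\in(0,1]$, a partition of $T$ rounds into $B$ consecutive *blocks* of equal length, and a *price rule*. The price rule assigns each item a level in each round, using only the outcomes of earlier rounds.

A schedule is executed as follows.

> **Algorithm 1 (Run of a schedule)**
>
> Let $F$ be the set of bidders with label $0$. Let $\psi=\max_{i\in F}v_i(M)$, or $\psi=0$ if $F=\emptyset$. For $t=1,\dots,T$:
>
> 1. If $t$ is the first round of a block, mark every item *unsold*.
> 2. For each item $j$, obtain a level $\ell_{j,t}$ from the price rule. Set $p_{j,t}=\pi_{\ell_{j,t}}$ and $\mathrm{load}_{j,t}=0$.
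> 3. For each bidder $i$ with label $t$, in order:
>    - let $A$ be the set of unsold items $j$ with $\mathrm{load}_{j,t}<q$;
>    - compute a $q$-capped lottery $y_i$ on $A$ that maximizes her utility at the current prices;
>    - draw $S_i\sim y_i$ and mark its items *sold*;
>    - add $y_i(j)$ to $\mathrm{load}_{j,t}$ for every $j$.
> 4. Call $j$ *saturated in round $t$* if $\mathrm{load}_{j,t}\ge q$.

Ties between lotteries are resolved by a fixed deterministic rule. Within one block, the sets $S_i$ are pairwise disjoint.

The Main Mechanism is given a list of schedules with $Z$ blocks in total. With probability $1/2$, it chooses one of these $Z$ blocks uniformly and calls it *live*. It then runs the schedule containing that block, in three stages.

1. **Gathering stage.** Query the bidders of $F$ to obtain $\psi$.
2. **Preprocessing stage.** Run the blocks before the live block. Their sales are only simulated.
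3. **Selection stage.** Run the live block. Each of its bidders receives $S_i$ and pays the posted prices of its items.

All other bidders receive nothing and pay nothing.

With the remaining probability $1/2$, it runs the *Threshold Mechanism*. This draws labels with $T=1$ and performs the Gathering stage. It then sells $M$ at price $\psi$ to the first remaining bidder who outranks every member of $F$.

**Lemma 9.** *The Main Mechanism is truthful in expectation, and an honest bidder never has negative utility. If every schedule has $q=1$, the mechanism is universally truthful.*

*Proof.* The labels and the live block do not depend on any report. A bidder outside the live block has utility zero whatever she says.

A bidder in the live block is queried only at her own turn, when $A$, $q$ and the prices are already fixed. Any report gives her some $q$-capped lottery on $A$ at these prices, and the honest report gives her the best one. For $q=1$, any report gives her a single set and no draw is needed. Her realized utility when honest is non-negative by Proposition 3.

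The Threshold Mechanism makes take-it-or-leave-it offers. Identifiers affect the outcome only when the bidder is indifferent. ∎

**Convention.** From now on, $\mathbb E$ and $\Pr$ are conditional on the event $i^*\in F$. On this event $\psi=V$, and the labels of the bidders in $N'$ are still independent with their original distribution.

For the analysis, we run Algorithm 1 through all $T$ rounds. Its *trial welfare* is $W=\sum_{i\notin F}v_i(S_i)$, summed over all blocks.

**Lemma 10.** *Let $W_s$ be the trial welfare of schedule $s$. The unconditional expected welfare of the Main Mechanism is at least*
$$\frac V8+\frac1{4Z}\sum_s\mathbb E[W_s].$$

*Proof.* In the Threshold Mechanism, with probability $1/4$ the second-ranked bidder is in $F$ and $i^*$ is not. Then $i^*$ buys $M$. This contributes $V/8$.

With probability $1/4$, a schedule is run and $i^*\in F$. Given this, each of the $Z$ blocks is live with probability $1/Z$. The full run of a schedule does not depend on which of its blocks is live. This gives the second term. ∎

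## 4 The Simple Mechanism and the Gap Mechanism

We judge the prices of a run against reference prices that are defined in hindsight, from the same run.

**Definition 11 [reference price, blocked].** Let $h_j^*$ be one more than the highest level at which item $j$ is saturated during the run, or $1$ if it is never saturated. Its *reference price* is $p_j^*=\pi_{h_j^*}$.

Item $j$ is *blocked in round $t$* if at least one of the following holds:

1. it is saturated in round $t$;
2. it is sold at some time in the block containing $t$;
3. $\ell_{j,t}>h_j^*$.

The set of items blocked in round $t$ is $D_t$.

Since $\pi_L>V$, Proposition 3 shows that no item is ever saturated at level $L$. Hence $h_j^*\le L$, and $p_j^*$ is well defined.

Let $\mathrm{Rev}=\sum_{j,t}p_{j,t}\,\mathrm{load}_{j,t}$, where each load is taken at the end of its round.

**Observation 12.** *In every run, $q\sum_jp_j^*\le qV+2\,\mathrm{Rev}$.*

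*Proof.* If $h_j^*=1$, then $p_j^*=V/m$. Otherwise, in some round $j$ has price $p_j^*/2$ and load at least $q$. It then contributes at least $qp_j^*/2$ to Rev. ∎

### 4.1 The Simple Mechanism

The *Simple Mechanism* is the Main Mechanism with a single schedule, in which $q=1$ and $T=B=R$. Its price rule is binary search, as in [1].

> **Algorithm 2 (Simple price rule, for one item)**
>
> Start with $(\mathrm{lo},\mathrm{hi})=(0,2^R)$. In each round:
>
> 1. Use the level $\ell=(\mathrm{lo}+\mathrm{hi})/2$.
> 2. If the item is saturated, set $\mathrm{lo}=\ell$. Otherwise set $\mathrm{hi}=\ell$.

**Lemma 13.** *In every run of this schedule, every item is unblocked in at least one round.*

*Proof.* Fix an item $j$. After $R$ rounds we have $\mathrm{hi}=\mathrm{lo}+1$. Moreover, lo is the highest level at which $j$ was saturated, or $0$ if there is none. Thus $\mathrm{hi}=h_j^*\le L<2^R$.

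It follows that hi received its final value in some round $t$. In that round, $j$ had level $h_j^*$ and was not saturated. In this schedule each block is one round, and an item is sold exactly when it is saturated. So $j\notin D_t$. ∎

### 4.2 The Gap Mechanism

Define
$$a_0=8,\qquad a_{k+1}=a_k+\lfloor a_k/8\rfloor,\qquad \eta_k=2^{-a_k},\qquad q_k=\eta_k^4 .$$
Let $K$ be the least positive integer with $q_K\le1/m$. Since $a_{k+1}\ge\frac{17}{16}a_k$, we have $K=O(\log\log m)$.

The $a_k$ are strictly increasing integers, and $4a_{k+1}\le\frac92a_k\le5a_k-4$. Therefore
$$\sum_k\eta_k\le2^{-7}\qquad\text{and}\qquad 6\eta_kq_k\le q_{k+1}.\tag{1}$$

The *Gap Mechanism* is the Main Mechanism with schedules $k=0,\dots,K-1$. Schedule $k$ has cap $q_k$. It has $B_k=\lceil\eta_kR\rceil$ blocks of $\eta_k^{-3}$ rounds each, and it uses the following price rule with $\eta=\eta_k$.

> **Algorithm 3 (Gap price rule, for one item)**
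>
> Start with weight $1$ on every level in $[L]$. In each round:
>
> 1. Use the least level $\ell$ such that levels $1,\dots,\ell$ carry at least an $\eta$ fraction of the total weight.
> 2. If the item is saturated, set to zero the weights of all levels $h\le\min\{\ell,L-1\}$.
> 3. Otherwise, multiply by $1+\eta$ the weights of all levels $h<\ell$.

Level $L$ always keeps positive weight, so the rule is defined for all reports.

**Lemma 14.** *Consider schedule $k$, and fix any labels with $i^*\in F$ and any permutation $\sigma$. For every item $j$,*
$$\frac1T\sum_{t=1}^T\Pr[j\in D_t]\le6\eta_k,$$
*where the probability is over the draws from the lotteries.*

*Proof.* Write $\eta=\eta_k$ and $q=q_k$. Let $c$ be the number of rounds in which $j$ is saturated. Let $d$ be the number of rounds in which $\ell_{j,t}>h_j^*$.

By the definition of $h_j^*$, its weight is never set to zero. The item is unsaturated in each of the $d$ rounds with a higher level. So the final weight of $h_j^*$ is $(1+\eta)^d$.

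A saturated round has $\ell<L$, and hence multiplies the total weight by at most $1-\eta$. In any other round, the levels below $\ell$ carry less than an $\eta$ fraction of the weight. The total is then multiplied by at most $1+\eta^2$. Consequently,
$$(1+\eta)^d\le L\,(1-\eta)^c\,(1+\eta^2)^T .$$
We have $\ln(1+\eta)\ge\eta/2$ and $\eta^2T=B_k/\eta\ge R\ge\ln L$. Taking logarithms gives
$$\frac\eta2\,d+\eta c\le\ln L+\eta^2T\le2\eta^2T .$$
Thus $c+d\le4\eta T$ in every run. This accounts for conditions 1 and 3 of Definition 11.

For condition 2, fix a block. In each of its rounds, the load of $j$ grows only while it is below $q$, and by at most $q$ at a time. So the loads of $j$ in the block sum to at most $2q\eta^{-3}=2\eta$.

Given the history before her turn, bidder $i$ draws $j$ with probability $y_i(j)$. The expected number of sales of $j$ in the block therefore equals the expected sum of its loads. Hence $j$ is sold in the block with probability at most $2\eta$. Adding the two bounds proves the lemma. ∎

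## 5 Prediction

A single bidder's purchase may change all later purchases and prices. It cannot change anything before her turn. We use this to predict her options from a run in which she does not take part.

Fix a schedule. A run is determined by independent random variables: the labels, the permutation $\sigma$, and one seed per bidder for drawing from her lottery.

For $i\in N'$, the *run without $i$* is obtained by changing her label to $0$ and keeping all the other variables. It also has $\psi=V$, and it is independent of her actual label. Let $D_t^{-i}$ and $p_j^{*,-i}$ denote its blocked sets and reference prices.

**Definition 15 [$q$-solution, LP, surv].** A *$q$-solution* is a family $x=(x_i)_{i\in N'}$ of lotteries with $\sum_ix_i(j)\le q$ for every item $j$. Let $\mathrm{LP}(q)$ be the maximum of $\sum_iv_i(x_i)$ over all $q$-solutions. The *surviving value* of $x$ under the schedule is
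$$\mathrm{surv}(x)=\sum_{i\in N'}\frac1T\sum_{t=1}^T\mathbb E\big[v_i(X_i\setminus D_t^{-i})\big],$$
where $X_i\sim x_i$ is independent of all other randomness.

**Theorem 16.** *For every schedule with cap $q$ and every $q$-solution $x$,*
$$4\,\mathbb E[W]\ge\mathrm{surv}(x)-2qV .$$

*Proof.* Let $u_i\ge0$ be the utility of the lottery $y_i$, with $u_i=0$ for $i\in F$. Let $U=\sum_iu_i$. Then $U+\mathrm{Rev}=\sum_{i\notin F}v_i(y_i)$, and so
$$\mathbb E[W]=\mathbb E[U]+\mathbb E[\mathrm{Rev}].\tag{2}$$

Fix $i\in N'$ and all the random variables except her label. This fixes the run without $i$. Suppose that her label is $t\ge1$. Until her turn, the actual run coincides with the run without $i$. So at her turn, every item $j\notin D_t^{-i}$ is unsold, has load below $q$, and has price at most $p_j^{*,-i}$.

Since $x_i(j)\le q$, the distribution of $X_i\setminus D_t^{-i}$ is one of the lotteries available to her. She receives a best one. Hence
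$$u_i\ge\mathbb E_{X_i}\big[v_i(X_i\setminus D_t^{-i})\big]-\sum_jx_i(j)\,p_j^{*,-i}.$$
This holds for each fixed outcome of the other variables, so it does not matter that $D_t^{-i}$ depends on events after her turn.

Her label is $t$ with probability $1/(2T)$, independently of the run without $i$. Averaging, and then summing over $i\in N'$, gives
$$2\,\mathbb E[U]\ge\mathrm{surv}(x)-\sum_j\sum_{i\in N'}x_i(j)\,\mathbb E[p_j^{*,-i}].\tag{3}$$

The run without $i$ is distributed as the actual run conditioned on $i\in F$. This event has probability $1/2$, and $p_j^*\ge0$. Therefore $\mathbb E[p_j^{*,-i}]\le2\,\mathbb E[p_j^*]$. By $\sum_ix_i(j)\le q$ and Observation 12, the double sum in (3) is at most
$$2q\sum_j\mathbb E[p_j^*]\le2qV+4\,\mathbb E[\mathrm{Rev}].$$
Thus $2\,\mathbb E[U]+4\,\mathbb E[\mathrm{Rev}]\ge\mathrm{surv}(x)-2qV$. The theorem follows from (2) and $U\ge0$. ∎

## 6 Structural Theorem

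We first bound the function LP. It is non-decreasing, and for $q\in(0,1]$,
$$q\,(\mathrm{OPT}-V)\le\mathrm{LP}(q)\le qmV.\tag{4}$$
For the lower bound, let $(O_i)$ be an optimal allocation, and give each $i\in N'$ the set $O_i$ with probability $q$. For the upper bound, $v_i(S)\le V|S|$ implies $\sum_iv_i(x_i)\le V\sum_j\sum_ix_i(j)\le qmV$.

The next theorem is the only place where subadditivity is used.

**Theorem 17.**

1. *For the schedule of the Simple Mechanism, there is a $1$-solution $x$ with $\mathrm{surv}(x)\ge(\mathrm{OPT}-V)/R$.*
2. *For schedule $k$ of the Gap Mechanism, there is a $q_k$-solution $x$ with $\mathrm{surv}(x)\ge\mathrm{LP}(q_k)-\mathrm{LP}(q_{k+1})$.*

*Proof.* For Item 1, let $x_i$ be concentrated on $O_i$. Apply Lemma 13 to the run without $i$. It shows that the sets $O_i\setminus D_t^{-i}$, for $t\in[R]$, cover $O_i$. By subadditivity,
$$\sum_{t=1}^Rv_i(O_i\setminus D_t^{-i})\ge v_i(O_i).$$
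Divide by $R$, take expectations, and sum over $N'$.

For Item 2, let $x$ attain $\mathrm{LP}(q_k)$. Let $\tau$ be an independent uniformly random round. Define $x_i'$ to be the distribution of $X_i\cap D_\tau^{-i}$. By subadditivity,
$$v_i(X_i\setminus D_\tau^{-i})\ge v_i(X_i)-v_i(X_i\cap D_\tau^{-i}).$$
Hence $\mathrm{surv}(x)\ge\mathrm{LP}(q_k)-\sum_iv_i(x_i')$.

Lemma 14 holds for all labels with $i^*\in F$, so it applies to the run without $i$. Since $X_i$ is independent of that run and of $\tau$,
$$x_i'(j)=x_i(j)\,\Pr[j\in D_\tau^{-i}]\le6\eta_k\,x_i(j).$$
By (1), $\sum_ix_i'(j)\le6\eta_kq_k\le q_{k+1}$ for every $j$. So $x'$ is a $q_{k+1}$-solution, and $\sum_iv_i(x_i')\le\mathrm{LP}(q_{k+1})$. ∎

## 7 Main Result

**Theorem 18.** *For subadditive bidders, the following hold both off-line and in random order.*

1. *The Gap Mechanism is truthful in expectation and has ratio $O(\log\log m)$.*
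2. *The Simple Mechanism is universally truthful and has ratio at most $16R^2=O((\log\log m)^2)$.*

*Both mechanisms run in polynomial time with value and demand queries, and never give an honest bidder negative utility.*

*Proof.* The incentive properties follow from Lemma 9. Each bidder is queried and served only at her own turn, so Observation 7 gives the random-order implementation.

For the running time, every $k<K$ has $1/q_k\le\max\{2^{32},m\}$. So every schedule has $O(mR)$ rounds, and the weights in Algorithm 3 have polynomial bit length. Each lottery is computed by Proposition 3. It remains to bound the welfare.

**The Gap Mechanism.** By (1), the total number of blocks is
$$Z=\sum_{k<K}\lceil\eta_kR\rceil\le K+2^{-7}R=O(\log\log m).$$
Apply Theorem 16 and Item 2 of Theorem 17 to each schedule, and add the results. The gaps telescope:
$$4\sum_{k<K}\mathbb E[W_k]\ge\mathrm{LP}(q_0)-\mathrm{LP}(q_K)-2V\sum_{k<K}q_k .$$
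By (4), $\mathrm{LP}(q_0)\ge2^{-32}(\mathrm{OPT}-V)$ and $\mathrm{LP}(q_K)\le V$. Also $2^{-32}+2\sum_kq_k\le1$. So the right-hand side is at least $2^{-32}\,\mathrm{OPT}-2V$.

By Lemma 10, the expected welfare is at least
$$\frac V8+\frac{2^{-32}\,\mathrm{OPT}-2V}{16Z}\ge\frac{\mathrm{OPT}}{2^{36}Z}=\Omega\Big(\frac{\mathrm{OPT}}{\log\log m}\Big).$$

**The Simple Mechanism.** Here $Z=R$. Theorem 16 and Item 1 of Theorem 17 give
$$4\,\mathbb E[W]\ge\frac{\mathrm{OPT}-V}{R}-2V.$$
By Lemma 10 and $R\ge2$, the expected welfare is at least
$$\frac{\mathrm{OPT}}{16R^2}+V\Big(\frac18-\frac1{8R}-\frac1{16R^2}\Big)\ge\frac{\mathrm{OPT}}{16R^2}.\qquad\blacksquare$$

## 8 Discussion

We have not tried to optimize the constants. The ratio of the Gap Mechanism is of order $K+R$. The term $K$ pays for not knowing which gap of LP is large. The term $R$ pays for learning prices when the cap is large; once $\eta_k\le1/R$, a schedule has a single block and needs no simulated sales. A ratio of $o(\log\log m)$ by this route would have to reduce both terms.

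It remains open whether $O(\log\log m)$ is possible with universal truthfulness. For XOS bidders, blocking each item in a small fraction of the rounds destroys only a small fraction of the value on average. For subadditive bidders this is false, as the following example shows.

Take $T>c$, let the items be the $c$-element subsets of $[T]$, and block each item in the rounds that it contains. Let $v(S)$ be the least size of a set of rounds such that every item of $S$ is unblocked in one of them. This valuation is monotone and subadditive. It has $v(M)=c+1$, yet $v(M\setminus D_t)=1$ in every round, however small $c/T$ is.

The Gap Mechanism recovers such lost value at a smaller cap. A universally truthful mechanism would need a substitute for the cap that remains effective when the bidder knows all the coins.

## References

1. S. Assadi, T. Kesselheim and S. Singla. Improved truthful mechanisms for subadditive combinatorial auctions: breaking the logarithmic barrier. *SODA*, 2021. arXiv:2010.01420.
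2. S. Assadi and S. Singla. Improved truthful mechanisms for combinatorial auctions with submodular bidders. *FOCS*, 2019.
3. J. Correa and A. Cristi. A constant factor prophet inequality for online combinatorial auctions. *STOC*, 2023.
4. S. Dobzinski. Two randomized mechanisms for combinatorial auctions. *APPROX*, 2007.
5. S. Dobzinski. Breaking the logarithmic barrier for truthful combinatorial auctions with submodular bidders. *STOC*, 2016.
6. S. Dobzinski, H. Fu and R. Kleinberg. Truthfulness via proxies. arXiv:1011.3232, 2010.
7. S. Dobzinski, N. Nisan and M. Schapira. Approximation algorithms for combinatorial auctions with complement-free bidders. *STOC*, 2005.
8. S. Dobzinski, N. Nisan and M. Schapira. Truthful randomized mechanisms for combinatorial auctions. *STOC*, 2006.
9. P. Dütting, T. Kesselheim and B. Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. *FOCS*, 2020.
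10. U. Feige. On maximizing welfare when utility functions are subadditive. *SIAM Journal on Computing*, 39(1), 2009.
11. M. Grötschel, L. Lovász and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
12. O. Lachish. $O(\log\log\mathrm{rank})$ competitive ratio for the matroid secretary problem. *FOCS*, 2014. arXiv:1403.7343.
13. R. Lavi and C. Swamy. Truthful and near-optimal mechanism design via linear programming. *Journal of the ACM*, 58(6), 2011.
14. N. Littlestone and M. K. Warmuth. The weighted majority algorithm. *Information and Computation*, 108(2), 1994.
15. C. MacRury, R. Neogi, K. Pashkovich, S. Singla, S. M. Sundaram and C. Swamy. Efficient algorithms for online subadditive combinatorial allocations. arXiv:2610.09050, 2026.
16. N. Nisan and I. Segal. The communication requirements of efficient allocations and supporting prices. *Journal of Economic Theory*, 129(1), 2006.
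17. F. V. Qiu and S. M. Weinberg. Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. *STOC*, 2024.
18. A. Rubinstein and S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517, 2026.
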